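\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}
\newcommand{\uu}{\underline u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Generalized KdV equation at the critical regularity]{The defocusing supercritical generalized KdV equation: Global well-posedness at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\partial_tu+\partial_x^3u-\partial_x(u^{k+1})=0$, with $k\ge6$ even, for large data in the critical space $H^{s_k}(\R)$, $s_k=\frac12-\frac2k$. We prove that the solution exists for all positive times if $\|P_{>N}u_0\|_{L^2(N^2,\infty)}=O(N^{-s_k-\delta})$ for some $\delta>0$. In particular, an arbitrarily small power of decay at $+\infty$ suffices, with no additional regularity. If $|x|^\alpha u_0\in L^2$ for some $\alpha>s_k/2$, the solution is bounded in $H^{s_k}$ and scatters. For data without decay, we obtain global solutions within a factor $\exp(C\sqrt{\log|\xi|})$ of the critical regularity.
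\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real solutions of the initial value problem (IVP) for the defocusing generalized Korteweg-de Vries (gKdV) equation
\begin{equation}\label{gkdv}
\begin{cases}
\partial_tu+\partial_x^3u-\partial_x(u^{k+1})=0,\quad x\in\R,\ t>0,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $k\ge6$ is an even integer.

We first recall what happens for the smaller even powers. When $k=2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT3} proved global well-posedness in $H^s(\R)$, $s>1/4$. When $k=4$, the successive results of Fonseca, Linares and Ponce \cite{FoLP}, Farah \cite{Fa}, and Miao, Shao, Wu and Xu \cite{MSWX} were completed by Dodson \cite{Do1}, who proved global well-posedness and scattering in $L^2(\R)$.

The scaling $u\mapsto\lambda^{2/k}u(\lambda x,\lambda^3t)$ preserves the equation and the norm of $\dot H^{s_k}$, where
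$$s_k=\frac12-\frac2k.$$
Kenig, Ponce and Vega \cite{KPV} solved \eqref{gkdv} locally in $H^s$ for all $s\ge s_k$, and globally for small data. The flow conserves the $L^2$ norm and the energy
$$E(u)=\int e(u)\,dx,\qquad e(u)=\frac12u_x^2+\frac{u^{k+2}}{k+2}.$$
Hence $H^1$ solutions are global, and Farah, Linares, Pastor and Visciglia \cite{FLPV} showed that they scatter. For $k\ge6$ no conservation law is known at the level of $H^{s_k}$. The best result for large data below the energy space that we know of in the literature is the following.

\begin{theorem}[Farah, Linares and Pastor \cite{FLP}]\label{old}
The IVP \eqref{gkdv} is globally well-posed in $H^s(\R)$ for $s>\frac{4(k-1)}{5k}$.
\end{theorem}

Our goal is to reach the endpoint $s=s_k$. Let $P_{>N}$ be a smooth projection to the frequencies $|\xi|>N$. The main result is the following.

\begin{theorem}\label{T1}
Let $u_0\in H^{s_k}(\R)$. Assume that, for some $C,\delta>0$ and all dyadic $N\ge1$,
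\begin{equation}\label{hyp}
\|P_{>N}u_0\|_{L^2(N^2,\infty)}\le CN^{-s_k-\delta}.
\end{equation}
Then the local solution of \eqref{gkdv} extends to $u\in C([0,\infty);H^{s_k}(\R))$.
\end{theorem}

Condition \eqref{hyp} involves no smallness. It depends only on the restriction of $u_0$ to a half-line $(R,\infty)$, with $R$ as large as we wish. It holds for every $u_0\in H^s$, $s>s_k$, so Theorem \ref{T1} extends the range in Theorem \ref{old} to all subcritical indices. It also holds for data with no more than critical regularity. Indeed, if $\langle x\rangle^\delta u_0\in H^{s_k}$, then a smooth cutoff of $u_0$ to $x>N^2/2$ has $H^{s_k}$ norm $O(N^{-2\delta})$, which gives \eqref{hyp}. The symmetry $(x,t)\mapsto(-x,-t)$ then yields the next statement.

\begin{corollary}
If $\langle x\rangle^\delta u_0\in H^{s_k}(\R)$ for some $\delta>0$, then the solution exists in $H^{s_k}(\R)$ for all $t\in\R$.
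\end{corollary}

With somewhat more decay we can describe the solution for large times. Let $U(t)=e^{-t\partial_x^3}$.

\begin{theorem}\label{T2}
Let $u_0\in H^{s_k}(\R)$ and $|x|^\alpha u_0\in L^2(\R)$ for some $\alpha>s_k/2$. Then the solution is global and bounded in $H^{s_k}$. Moreover, there are $u_\pm\in H^{s_k}(\R)$ such that $\|u(t)-U(t)u_\pm\|_{H^{s_k}}\to0$ as $t\to\pm\infty$.
\end{theorem}

If no decay is assumed, less than any power of extra regularity is enough.

\begin{theorem}\label{T3}
There is $C_1=C_1(k)$ such that the solution is global in $H^{s_k}(\R)$ whenever
$$\int\langle\xi\rangle^{2s_k}e^{C_1\sqrt{\log\langle\xi\rangle}}\,|\widehat{u_0}(\xi)|^2\,d\xi<\infty.$$
\end{theorem}

\begin{remark}
Every $u_0\in H^{s_k}$ satisfies \eqref{hyp} with $\delta=0$. We have not been able to treat this case, so global existence for \emph{all} data in $H^{s_k}$ is not proved here. Waves of frequency $N$ travel to the left with speed about $N^2$. The data we miss contain such waves, of nearly critical size, in $x>N^2$ for infinitely many $N$, and these waves may all reach a bounded region at the same time.
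\end{remark}

The proofs have three ingredients. The first is a weighted version of the $I$-method of \cite{CKSTT4}, the method used in \cite{FLP}. We bound the energy increment by means of density-flux identities and interaction Morawetz estimates. This scheme is due to Ifrim and Tataru \cite{IT1,IT4}, and builds on the work of Planchon and Vega \cite{PV}. An induction on the frequency, in the spirit of Dodson's long-time Strichartz estimates \cite{Do2}, makes the estimate valid on very long time intervals. Combined with Kato's monotonicity \cite{Ka}, it controls the energy on a right half-line.

The second ingredient shows that the solution stays small to the left of a line of large speed, so that it cannot absorb the rough waves that have already left. This step loses a logarithm, which we recover from the square summability of the dyadic pieces of $u_0$.

The third ingredient, used for Theorem \ref{T2}, is a monotonicity formula for the mass on the left plus the energy on the right. Its positivity is of the same nature as that of Tao's inequality \cite{Ta} between the centers of mass and energy. For the Schr\"odinger equation, large data results at critical regularity under extra integrability were obtained by Dodson \cite{Do3}; see also \cite{MMSZ} for recent work below the energy space.

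Section \ref{S2} fixes the notation and recalls the local theory. Section \ref{S3} contains the almost conservation laws and the proof of Theorem \ref{T3}. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S4} and \ref{S5}.

\section{Notation and Preliminaries}\label{S2}

We write $p=k+1$ and $\sigma=s_k$, so that $2\sigma=1-4/k$. The letter $c$ denotes small positive constants that depend only on $k$. The symbol $\iint$ denotes integration in $x$ and $t$. We set
$$\tau_yf=f(\cdot+y),\qquad \Delta_hf=f-\tau_{-h}f,\qquad \cA f=\langle\cdot\rangle^{-10}*f.$$

The numbers $N,M,\lambda,\mu,\nu$ are dyadic. Fix an even smooth function $\phi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $f_{\le\nu}=P_{\le\nu}f=\phi(D/\nu)f$, $f_{>\nu}=f-f_{\le\nu}$ and $f_\nu=P_\nu f=f_{\le\nu}-f_{\le\nu/2}$. Let $z_\nu=P_\nu^+u$ be the positive frequency part of $u_\nu$, so that $u_\nu=z_\nu+\bar z_\nu$.

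A linear or multilinear multiplier with symbol in $C_c^\infty$ is an average of translations against a Schwartz kernel. In particular, a smooth multiplier at scale $\nu$ is bounded on $L^q(w\,dx)$ if $w(x+y)\lesssim\langle\nu y\rangle^{20}w(x)$. We use this without comment. For such weights, for example, $\int w|\partial_xu_\nu|^2\sim\nu^2\int wu_\nu^2\sim\nu^2\int w|z_\nu|^2$. If $\|f_\mu\|_\infty\lesssim\mu^{2/k}$ for $\mu\in J$, the triangle inequality gives
\begin{equation}\label{sum}
\iint w\,e\Big(\sum_{\mu\in J}f_\mu\Big)\lesssim\Big(\sum_{\mu\in J}\Big(\mu^2\iint wf_\mu^2\Big)^{\frac1{k+2}}\Big)^{k+2}.
\end{equation}

For a space-time set $Q$ let
$$\|g\|_{S(Q)}=\|1_Qg\|_{L^{5k/4}_xL^{5k/2}_t},\qquad \|g\|_{X(Q)}=\|1_Qg\|_{L^5_xL^{10}_t}+\|1_Qg\|_{L^\infty_tL^2_x}.$$
We write $S(I)$ for $S(\R\times I)$. All exponents are at least $2$, so $\|g\|_{X(\bigcup Q)}^2\lesssim\sum\|g\|_{X(Q)}^2$. H\"older's inequality gives
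\begin{equation}\label{holder}
\|g\|_S\le\|g\|_X^{4/k}\|g\|_\infty^{1-4/k},\qquad
\|f^p-g^p\|_{L^1_xL^2_t}\lesssim(\|f\|_S^k+\|g\|_S^k)\|f-g\|_X .
\end{equation}

\begin{lemma}\label{linear}
If $(\partial_t+\partial_x^3)g=\partial_xF+G$ on an interval containing $t_1$, then
$$\|g\|_X+\||D|^{-1/4}g\|_{L^4_xL^\infty_t}\lesssim\|g(t_1)\|_2+\|F\|_{L^1_xL^2_t}+\|G\|_{L^1_tL^2_x}.$$
Moreover, $\|U(t)f\|_{S(\R)}\lesssim\|f\|_{\dot H^\sigma}$.
\end{lemma}
\begin{proof}
See \cite{KPV}, \cite[Lemma 2.1]{KKSV} and \cite[Section 2]{FP}.
\end{proof}

\begin{theorem}\label{local}
Each $u_0\in H^\sigma$ has a unique maximal solution $u\in C([0,T^*);H^\sigma)$ whose $S$ and $X$ norms are finite on compact time intervals. On such intervals $u$ depends continuously on $u_0$, and is a limit of $H^\infty$ solutions. Furthermore:
\begin{itemize}
\item[(i)] If $\|u\|_{S([0,T^*))}<\infty$, then $T^*=\infty$ and $u$ scatters in $H^\sigma$.
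\item[(ii)] For each $K$ there is $\delta(K)>0$ with the following property. If $\|u(t_1)\|_{H^\sigma}\le K$ and $\|U(t-t_1)u(t_1)\|_{S(I)}\le\delta(K)$, where $I=[t_1,t_2)$ and $t_2\le\infty$, then $u$ exists on $I$ and $\|u\|_{S(I)}<\infty$.
\item[(iii)] If $\|u_0\|_{\dot H^\sigma}$ is small, then $\|u\|_{S(\R)}+\|u\|_{L^\infty_t\dot H^\sigma}\lesssim\|u_0\|_{\dot H^\sigma}$.
\end{itemize}
\end{theorem}
\begin{proof}
For the theory in $\dot H^\sigma$ see \cite[Theorems 2.15 and 2.17]{KPV} and \cite[Theorems 1.2--1.4]{FP}. The statements in $L^2$ follow from Lemma \ref{linear} and \eqref{holder}, after splitting the time interval into pieces where the $S$ norm is small.
\end{proof}

We measure the size of $f$ at and above the frequency $N$ by the scale-invariant quantity
$$[f]_N=N^{\sigma-1}E(f_{\le N})^{1/2}+\|f_{>N}\|_{\dot H^\sigma}.$$
The following facts come from Bernstein's inequality and the bound $\|f\|_\infty^{2+k/2}\lesssim E(f)$. We have $[f+g]_N\lesssim[f]_N+[g]_N$ and $[f]_N\lesssim N^{\sigma-1}E(f)^{1/2}$. If $\|f\|_{\dot H^\sigma}\le1$, then $[f]_N\lesssim\|f\|_{\dot H^\sigma}$. As $N\to\infty$, $[f]_N\to0$ uniformly on compact subsets of $H^\sigma$. Finally, if $[f]_N\le\eta\le1$ and $\nu\ge N$, then
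\begin{equation}\label{bern}
[f]_\nu\lesssim\eta,\qquad\|f_\nu\|_2\lesssim\eta\nu^{-\sigma},\qquad\|f_{\le\nu}\|_\infty\lesssim\eta^c\nu^{2/k}.
\end{equation}

We now record the local conservation laws. Put
$$j(v)=3v_x^2+\tfrac{2p}{p+1}v^{p+1},\qquad q(v)=\tfrac32v_{xx}^2+2pv^{p-1}v_x^2+\tfrac12v^{2p}.$$
Both are nonnegative. If $u$ is a solution, $v=u_{\le\nu}$ and $R=P_{\le\nu}(u^p)-v^p$, then
\begin{align}
(\partial_t+\partial_x^3)v^2-\partial_xj(v)&=2vR_x=:\cR^m_\nu,\label{lawm}\\
(\partial_t+\partial_x^3)e(v)-\partial_xq(v)&=v_xR_{xx}+v^pR_x=:\cR^e_\nu.\label{lawe}
\end{align}
If $z=z_\nu$, $F=P_\nu^+(u^p)$ and $\pi(z)=\Im(\bar zz_x)$, then
\begin{align}
(\partial_t+\partial_x^3)|z|^2-3\partial_x|z_x|^2&=2\Re(\bar zF_x),\label{lawz}\\
(\partial_t+\partial_x^3)\pi(z)-3\partial_x\pi(z_x)&=\Im(\bar F_xz_x+\bar zF_{xx}).\label{lawp}
\end{align}
We call the right-hand sides of \eqref{lawm}--\eqref{lawp} the \emph{remainders} at frequency $\nu$.

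\section{Almost conservation laws}\label{S3}

\subsection{The weighted estimate}
Fix $\varphi\sim\langle x\rangle^{-3}$ and $\psi\sim\langle x\rangle^{-10}$, both of integral one and with spectrum in $[-1,1]$. They are obtained by convolving these powers with a nonnegative band-limited Schwartz function. Let $W(x)=\int_{-\infty}^x\varphi$, so that $W\sim\langle x\rangle^{-2}$ for $x<0$. A weight is \emph{$N$-admissible} if $w\equiv1$ or
$$w(x,t)=W\big((x-x_0+\beta t)/L\big),\qquad L\ge1/N,\quad0\le\beta\le N^2.$$

\begin{proposition}\label{main}
There are constants $\eta_0,c_0,C_0>0$, depending only on $k$, with the following property. Let $u$ be a solution on $I=[t_1,t_1+T]$ such that $[u(t)]_N\le\eta\le\eta_0$ on $I$, where $N\ge1$. Let $w$ be $N$-admissible and $r=c_0\log(1/\eta)$. For $\nu\ge N$ put
\begin{align*}
D_\nu={}&\sup_{\lambda\ge N}\min\Big\{\Big(\frac\lambda\nu\Big)^{\sigma},\Big(\frac\lambda\nu\Big)^{10}\Big\}\int(wu_\lambda^2)(t_1)\,dx\\
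&+\eta^2N^{-2\sigma}(1+TN^3)\min\Big\{1,\Big(\frac{C_0N}\nu\Big)^r\Big\}.
\end{align*}
\begin{itemize}
\item[(a)] For $\nu\ge N$ we have $\sup_I\int wu_\nu^2+\nu^2\iint w_xu_\nu^2\lesssim D_\nu$.
\item[(b)] Suppose $(1+TN^3)(C_0^2N/\nu)^r\le1$, and let $\cR$ be $\cR^m_\nu$ or $\nu^{-2}\cR^e_\nu$. For every smooth $\Theta(x,t)$ with bounded derivatives,
$$\Big|\iint\Theta\cR\Big|\lesssim\Big\|\frac\Theta w\Big\|_\infty D_{\nu/C_0}+\nu^{-2\sigma}\big(T^{\frac2{k+2}}\|\Theta_x\|_\infty+T\|\Theta_{xxx}\|_\infty\big).$$
\end{itemize}
The implicit constants depend only on $k$.
\end{proposition}

By \eqref{lawm} and \eqref{lawe}, both sides of these inequalities are continuous in $u\in C(I;H^\sigma)$. So we may assume that $u$ is an $H^\infty$ solution.

Let $\Gamma\ge8k$ be a dyadic constant, to be fixed below, and let $l_\nu=u_{\le\nu/\Gamma}$. For $\nu\ge N$ define $m_\nu=\sup_I\int w|z_\nu|^2$ and
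\begin{align*}
Z_\nu={}&m_\nu+\nu^2\iint w_x|z_\nu|^2\\
&+\nu^{2\sigma}\sup_y\iint w\Big(|z_\nu|^2\,\tau_ye(l_\nu)+\sum_{1/\Gamma\le\mu/\nu\le\Gamma}|\partial_x(z_\nu\tau_y\bar z_\mu)|^2\Big).
\end{align*}
Let $Z^1_\nu$ be this quantity for $w\equiv1$, and put
$$\Xi_\nu=\sup_{\mu\ge\nu}\mu^{2\sigma}Z^1_\mu,\qquad\cE_\nu=\sum_{\mu\ge\nu}(Z_\mu+\Xi_\nu m_\mu).$$
The main step is the inequality
\begin{equation}\label{rec}
Z_\nu\lesssim\int(wu_\nu^2)(t_1)\,dx+\eta^c\,\cE_{\nu/C_0},\qquad\nu\ge C_0N.
\end{equation}

We prove \eqref{rec} in the next three subsections. Since $\nu^{2\sigma}Z_\nu$ is scale-invariant, we rescale so that $\nu=1$. Then $L\ge C_0$, $\beta\le C_0^{-2}$, and \eqref{bern} holds at all frequencies above $1/C_0$. The constants are chosen in the order $\Gamma\ll K\ll1/\varepsilon\ll C_0\ll1/\eta_0$. We abbreviate $\Xi=\Xi_{1/C_0}$ and $\cE=\cE_{1/C_0}$, and we set
$$\uu=u_{\le4K},\qquad H=\sum_{1/K\le\mu\le K}|z_\mu|^2,\qquad\varrho_\mu(t)=\sum_{\mu/\Gamma<\lambda\le4K^2\mu}\|z_\lambda(t)\|_\infty.$$
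Note that $\|l_\mu\|_\infty+\varrho_\mu\lesssim\eta^c\mu^{2/k}$.

\subsection{Bilinear bounds}

\begin{lemma}\label{bil}
The following bounds hold for all $y,y'$.
\begin{itemize}
\item[(i)] $\iint w|z_\mu|^2(\tau_y|l_\mu|+\varrho_\mu)^{k+2}\lesssim\mu^{-2\sigma}(Z_\mu+\Xi m_\mu)$ for $\mu\ge1/K$.
\item[(ii)] $\iint wH\,\tau_y|\uu|^{k+2}\lesssim\cE$ and $\iint wH\,\tau_y|\uu|^k\,\tau_{y'}e(\uu)\lesssim\eta^c\cE$.
\item[(iii)] If $1/K\le\mu\le K$ and $g=\tau_y\uu$, then $\iint w|u_\mu g_{xxx}-(u_\mu)_{xx}g_x|^2\lesssim\langle y\rangle^2\cE$.
\end{itemize}
\end{lemma}
\begin{proof}
From $\|z\|_\infty^6\lesssim\|z\|_2^2\|\partial_x|z|^2\|_2^2$ we get $\int\varrho_\mu^6\,dt\lesssim\mu^{-6\sigma}\Xi$. Since $\varrho_\mu^{k-4}\lesssim\mu^{4\sigma}$, this proves (i).

For $1/K\le\mu\le K$ we have $|\uu|\lesssim|l_\mu|+\varrho_\mu$ and $e(\uu)\lesssim e(l_\mu)+\varrho_\mu^2$. Young's inequality gives $\varrho_\mu^2|\uu|^k\lesssim\|\uu\|_\infty^{(k-4)/3}(\varrho_\mu^6+|\uu|^{k+2})$. This proves (ii).

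For (iii), split $\uu$ into $l_\mu$ and the pieces $u_\lambda$, $\mu/\Gamma<\lambda\le4K$. The derivatives of $l_\mu$ are averages of translates of $\partial_xl_\mu$, so this part is controlled by $Z_\mu$. If $\lambda>\Gamma\mu$, then $u_\mu$ and $(u_\mu)_{xx}$ are averages of translates of $\partial_xl_\lambda$, and we use $Z_\lambda$. Moving the weight by $y$ costs a factor $\langle y\rangle^2$.

For the remaining $\lambda$ write $u_\mu g_{xxx}-(u_\mu)_{xx}g_x=\partial_x(u_\mu g_{xx}-(u_\mu)_xg_x)$, and separate positive and negative frequencies. We obtain averages of $\partial_x(f\bar g)$, of $fg_x-f_xg$, and of their conjugates, where now $f$ and $g$ are translates of $z_\mu$ and $z_\lambda$. The first expression appears in $Z_\mu$. For the second we use the identity
$$|fg_x-f_xg|^2=|\partial_x(f\bar g)|^2-\partial_x|f|^2\,\partial_x|g|^2.\qedhere$$
\end{proof}

\subsection{Structure of the remainders}

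\begin{lemma}\label{rem}
Each remainder $\cR$ at a frequency in $[1/\Gamma,\Gamma]$ can be written, independently of $w$, as $\cR_1+\partial_x\cR_2+\cR_3$, where:
\begin{itemize}
\item[(i)] $\iint w|\cR_1|\lesssim\eta^c\cE$.
\item[(ii)] $|\cR_2|\lesssim\cA H\cdot\cA|\uu|^k$. For $\cR^m$ one must add to this bound the term
$$\sum_{\lambda\ge1}\cA|l_\lambda|\cdot\cA\big(|z_\lambda|^2(|l_\lambda|+\varrho_\lambda)^{k-1}\big).$$
\item[(iii)] $\cR_3(t)$ has spectrum in $|\xi|\ge1/K$, and $\|\cR_3(t)\|_{L^1}\lesssim1$.
\end{itemize}
\end{lemma}
\begin{proof}
We treat the frequency $1$. The other cases differ only in the constants.

\emph{Step 1: very high frequencies.} Let $K_1=4\Gamma^2$. In $F$ and $R$, expand
$$u^p=u_{\le K_1}^p+\sum_{\mu>K_1}(u_{\le\mu}^p-u_{\le\mu/2}^p).$$
The function $u_\mu l_\mu^k$ has spectrum in $|\xi|\ge\mu/4$. So we may subtract $pu_\mu l_\mu^k$ from the $\mu$-th term without changing $F$ or $R$, and what is left contains two factors of frequency comparable to $\mu$. Hence the contribution of the sum to $F$, $R$ and their derivatives is bounded by
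$$\sum_{\lambda>4\Gamma}\cA\big(|z_\lambda|^2(|l_\lambda|+\varrho_\lambda)^{k-1}\big).$$
For $\cR^m$ we write $vR_x=\partial_x(vR)-v_xR$ for this part of $R$, which produces the additional term in (ii).

In every case the other factor is now $z$, $z_x$, $v_x$ or $v^p$, up to conjugation. Its square is $O(\cA e(l_\lambda))$. We apply the Cauchy--Schwarz inequality, Lemma \ref{bil}(i) and the bound $(|l_\lambda|+\varrho_\lambda)^{k-4}\lesssim\eta^c\lambda^{4\sigma}$. The $\lambda$-th term contributes to $\iint w|\cR_1|$ at most
$$(\lambda^{-2\sigma}Z_\lambda)^{1/2}\big(\eta^c\lambda^{2\sigma}(Z_\lambda+\Xi m_\lambda)\big)^{1/2}.$$
The sum over $\lambda$ is $O(\eta^c\cE)$.

\emph{Step 2: two frequencies are large.} The rest of $\cR$ consists of multilinear expressions in $\uu$, of degree $k+2$ or $2k+2$. Their symmetrized symbols $\Sigma(\xi_1,\xi_2,\dots)$ are smooth and compactly supported. They vanish if all $|\xi_i|\le1/(4p)$, because in that case the symbols of $z$ and $R$ vanish.

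Let $\zeta=\sum\xi_i$. The symbol $(1-\phi(K\zeta))\Sigma$ defines $\cR_3$, and (iii) follows from $E(\uu)\lesssim1$. On the support of $\phi(K\zeta)\Sigma$ at least two frequencies are bounded below by a constant that depends only on $k$. After a smooth partition of unity and a relabeling, these are $\xi_1$ and $\xi_2$. Any smooth symbol of degree $n$ with such a support gives an expression bounded by $\cA H\cdot\cA|\uu|^{n-2}$. For $n=2k+2$ this is an acceptable part of $\cR_1$, by Lemma \ref{bil}(ii).

\emph{Step 3: the cancellation in degree $k+2$.} On the hyperplane $\zeta=0$, the symbol $\Sigma$ is a sum of terms
\begin{equation}\label{form}
b(\xi)\sum_i\xi_i\,n(\xi_i),
\end{equation}
with $b$ smooth and $n$ smooth and even. Indeed, let $\phi_+$ be the symbol of $P_1^+$. For \eqref{lawz} we find $n(\xi)=\phi_+(|\xi|)^2$, and for \eqref{lawp} we find $n(\xi)=|\xi|\phi_+(|\xi|)^2$. For \eqref{lawm} and \eqref{lawe} we find, with $d=1$ and $d=3$ respectively, a multiple of
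$$\sum_i\xi_i^d\phi(\xi_i)^2-\prod_j\phi(\xi_j)\sum_i\xi_i^d.$$
In each case there is also the common factor $\prod_j\phi(\xi_j/K_1)$.

The difference between $\Sigma$ and the terms \eqref{form} is $\zeta$ times a smooth symbol. After the localization of Step 2, any such multiple of $\zeta$ contributes to $\partial_x\cR_2$. Next,
$$\sum_i\xi_in(\xi_i)=\zeta n(\xi_1)+\sum_{i\ge2}\xi_i\big(n(\xi_i)-n(\xi_1)\big),$$
and $n(\xi_i)-n(\xi_1)$ is a smooth multiple of $\xi_i^2-\xi_1^2$.

Call a symbol \emph{good} if it equals $\xi_i(\xi_i^2-\xi_1^2)b(\xi)$ with $b\in C_c^\infty$, and if $|\xi_1|,|\xi_j|\gtrsim1$ on the support of $b$ for some $j\ne1,i$. The terms with $i\ge3$ are good, with $j=2$. The term with $i=2$ is good in the region where $|\xi_j|\gtrsim1$ for some $j\ge3$. In the remaining region all $\xi_j$, $j\ge3$, are much smaller than $\xi_1$. There we write
$$\xi_2^2-\xi_1^2=(\xi_2-\xi_1)\Big(\zeta-\sum_{j\ge3}\xi_j\Big),$$
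and note that $\xi_j$ is a smooth multiple of $\xi_j(\xi_j^2-\xi_1^2)$. So we obtain only good symbols and multiples of $\zeta$.

A good symbol gives an average of products of three factors: the bilinear expression of Lemma \ref{bil}(iii), a translate of some $u_\mu$ with $1/K\le\mu\le K$, and $k-1$ translates of $\uu$. By the Cauchy--Schwarz inequality and Lemma \ref{bil}, its norm in $L^1(w\,dx\,dt)$ is at most a multiple of
$$\cE^{1/2}\Big(\sup_y\iint wH\,\tau_y|\uu|^{2k-2}\Big)^{1/2}\lesssim\eta^c\cE.$$
Here we used $2k-2>k+2$.
\end{proof}

\subsection{Interaction Morawetz estimates}
We now prove \eqref{rec}. Write $z=z_1$ and $l=l_1$.

\emph{The mass.} Integrate \eqref{lawz} against $w$. Since $|w_t|+|w_{xxx}|\lesssim C_0^{-2}w_x$, the terms with $w_t$ and $w_{xxx}$ are absorbed by $3\int w_x|z_x|^2$. The part $\cR_3$ contributes nothing, because $w$ has spectrum in $|\xi|\le1/C_0$. Also $\iint w_x|\cR_2|\lesssim\eta^c\iint w_xH\lesssim\eta^c\cE$. Hence the first two terms of $Z_1$ satisfy \eqref{rec}.

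\emph{Errors in the interaction functionals.} Fix $y_0\in\R$ and let $a(x)=\int_{-\infty}^{\varepsilon(x+y_0)}\psi$. Consider
$$\mathcal I(d_1,d_2)=\int_{\R^2}a(x-y)\,w(x)\,d_1(x)\,d_2(y)\,dx\,dy.$$
Here $d_1$ is $|z|^2$ or $\pi(z)$, and $d_2$ is $e(l)$, $|z_\mu|^2$ or $\pi(z_\mu)$, with $1/\Gamma\le\mu\le\Gamma$. We have
$$|d_1|\lesssim\cA|z|^2,\qquad|d_2|\lesssim\cA e(\uu),\qquad\|d_2\|_{L^1}\lesssim\eta^2,$$
so $|\mathcal I|\lesssim\eta^2m_1$. We compute $\frac d{dt}\mathcal I$ from \eqref{lawe}--\eqref{lawp}. After integration in time, the following terms are $O(\eta^c\cE)$, uniformly in $y_0$.
\begin{itemize}
\item The flux terms in which a derivative falls on $w$. They are $O(\eta^2\iint w_x|z|^2)$.
\item The remainder of $d_1$. It is tested against $w\,(a*d_2)$, which is $O(w)$ and has spectrum in $|\xi|<1/K$. So $\cR_3$ drops out and $\cR_1$ is covered by Lemma \ref{rem}(i). The part $\cR_2$ is tested against a function bounded by $w_x+w\,(a'*|d_2|)$, and Lemma \ref{bil}(ii) applies.
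\item The remainder of $d_2$. It is tested against $\int a(x-y)wd_1\,dx$, which is $O(m_1)$, and $\cR_3$ drops out again. Lemma \ref{rem}(i) with $w\equiv1$ bounds the contribution of $\cR_1$ by $\eta^c\,\Xi m_1$. For $\cR_2$ we use $H\lesssim\cA e(\uu)$ and Lemma \ref{bil}(ii).
\end{itemize}
The terms in which three derivatives fall on $a$ cancel, because $(\partial_x^3+\partial_y^3)a(x-y)=0$.

\emph{The first functional.} What remains of $\frac d{dt}\mathcal I(|z|^2,e(l))$ is
$$\int_{\R^2}a'(x-y)w(x)\big(-3|z_x(x)|^2e(l)(y)+|z(x)|^2q(l)(y)\big)\,dx\,dy.$$
With constants independent of $\Gamma$, we have
$$\int a'w|z|^2\,dx\lesssim\int a'w|z_x|^2\,dx,\qquad\int a'q(l)\,dy\lesssim(\Gamma^{-2}+\|l\|_\infty^k)\int a'e(l)\,dy.$$
We fix $\Gamma$ so large that the negative term dominates. Since $l$ is band-limited, $e(l)(x+y_0)\lesssim\int a'(x-y)e(l)(y)\,dy$. Therefore $\iint w|z|^2\tau_{y_0}e(l)\lesssim\eta^c\cE$.

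\emph{The second functional.} Let $\Psi(x,y)=z(x)\bar z_\mu(y)$ and $G=(\partial_x+\partial_y)\Psi$. Then
$$\mathcal I(\pi(z),|z_\mu|^2)-\mathcal I(|z|^2,\pi(z_\mu))=\int_{\R^2}aw\,\Im(\bar\Psi G).$$
What remains of its time derivative is $-3\int_{\R^2}a'w\,\Im(\bar\Psi_xG_x-\bar\Psi_yG_y)$. We have
$$\Im(\bar\Psi_xG_x-\bar\Psi_yG_y)=\Im\big(\bar G(\partial_x-\partial_y)G\big)+\tfrac12(\partial_x+\partial_y)\Im\big(G(\partial_x-\partial_y)\bar\Psi\big).$$
After an integration by parts, the last term puts a derivative on $w$.

On the spectrum of $G$ the symbol of $-i(\partial_x-\partial_y)$ is at least $1/2$. There it equals $b^2$ for some real $b\in C_c^\infty(\R^2)$. The weight $a'w$ has logarithmic derivatives of size $O(\varepsilon)$. Commuting it with $b(D)$ gives
$$\int a'w\,\Im\big(\bar G(\partial_x-\partial_y)G\big)=\int a'w|b(D)G|^2+O(\varepsilon)\int a'w|G|^2\gtrsim\int a'w|G|^2.$$
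Finally $|\partial_x(z\,\tau_{y_0}\bar z_\mu)(x)|^2=|G(x,x+y_0)|^2\lesssim\int a'(x-y)|G(x,y)|^2\,dy$. Hence the last part of $Z_1$ is also $O(\eta^c\cE)$, and \eqref{rec} is proved.

\subsection{Proof of Proposition \ref{main}}
Choose $c_0$ so that the factor $\eta^c$ in \eqref{rec} satisfies $\eta^{c/2}C_0^r\le1$. Choose $\eta_0$ so that $r\ge20$.

For (a), rescale so that $N=1$, and put $\omega(\nu)=\eta^2(1+T)\min\{1,(C_0/\nu)^r\}$. For $1\le\nu\le C_0$, the bounds \eqref{bern} give $Z_\nu\lesssim\omega(\nu)$ directly. Since $u$ is smooth, $Z_\nu$ decays faster than any power of $\nu$.

Take first $w\equiv1$. Then $m_\mu\lesssim\eta^2\mu^{-2\sigma}$, so \eqref{rec} gives
$$\Xi_\nu\le C\eta^2+C\eta^c\,\Xi_{\nu/C_0}\qquad(\nu\ge C_0).$$
Using this with $\nu=C_0$ we get $\Xi_1\lesssim\omega(1)$. Iterating, we obtain
\begin{equation}\label{Xi}
\Xi_\nu\lesssim\eta^2+\omega(\nu).
\end{equation}
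For general $w$, we insert \eqref{Xi} into \eqref{rec} and use $\sum_{\mu\ge1}m_\mu\lesssim1$. For $\nu\ge C_0$ this gives
$$Z_\nu\lesssim D_\nu+\eta^c\,\omega(\nu/C_0)+\eta^c\sum_{\mu\ge\nu/C_0}Z_\mu.$$
Now $\sum_{\mu\ge\nu/C_0}D_\mu\lesssim C_0^rD_\nu$. So the finite number $\Lambda=\sup_{\nu\ge1}Z_\nu/D_\nu$ satisfies $\Lambda\le C+C\eta^{c/2}\Lambda$. Hence $Z_\nu\lesssim D_\nu$, which contains (a).

For (b) we return to the original scale. The hypothesis and \eqref{Xi} give $\Xi_{\nu/C_0}\lesssim1$, and then $\cE_{\nu/C_0}\lesssim D_{\nu/C_0}$. Apply Lemma \ref{rem}, rescaled to the frequency $\nu$. The part $\cR_1$ gives the first term in (b), and $\cR_3$ gives the last. By Lemma \ref{bil}(i) with $w\equiv1$ and H\"older's inequality,
\begin{align*}
\iint|\cR_2|&\lesssim\sum_{\mu\ge\nu/K}\sup_y\iint|z_\mu|^2(\tau_y|l_\mu|+\varrho_\mu)^k\\
&\lesssim\sum_{\mu\ge\nu/K}(\mu^{-4\sigma})^{\frac k{k+2}}(T\mu^{-2\sigma})^{\frac2{k+2}}\lesssim T^{\frac2{k+2}}\nu^{-2\sigma}.
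\end{align*}
This gives the middle term. \qed

\begin{corollary}\label{cont}
If $[u(t)]_N\le\eta_0$ on $[0,T^*)$ for some $N\ge1$, then $T^*=\infty$.
\end{corollary}
\begin{proof}
Suppose $T^*<\infty$. Part (a) with $w\equiv1$ gives $\sup_t\|u_\nu(t)\|_2^2\lesssim D_\nu$, and $\sum\nu^{2\sigma}D_\nu<\infty$. So $u(t)$ is bounded in $H^\sigma$, and its high frequency tails are uniformly small. By Lemma \ref{linear} and Bernstein's inequality,
$$\|U(t)f_{\le\nu}\|_{S([0,\tau])}\lesssim_\nu\tau^{2/(5k)}\|f\|_2.$$
Theorem \ref{local}(ii) therefore gives an existence time that is uniform for the data $u(t)$, $t<T^*$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Suppose $T^*<\infty$. Let $M$ be large and $\epsilon=\exp(-\frac12C_1\sqrt{\log M})$. The hypothesis gives $[u_0]_M\lesssim\epsilon$. Take a dyadic $\Lambda\sim\epsilon^{-1/2}$, and put $N=M/\Lambda$ and $\eta=\Lambda^{-1/2}$.

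Consider an interval $[0,T]$ on which $[u]_N\le\eta$. If $C_1$ is large, then
$$r\log(\Lambda/C_0^2)\ge\tfrac14c_0\log^2\Lambda\ge10\log M.$$
So for $w\equiv1$ we have $\sum_{\nu\ge M/C_0}\nu^{2\sigma}D_\nu\lesssim\epsilon^2$. Part (a) of Proposition \ref{main} bounds $\|u_{>M}\|_{\dot H^\sigma}$, and part (b) with $\Theta=1$ bounds $E(u_{\le M})$. Together they give $[u(t)]_M\lesssim\epsilon$. Hence
$$[u(t)]_N\lesssim\Lambda\,[u(t)]_M\lesssim\Lambda^{-1},$$
which is less than $\eta/2$ for large $M$. The same bound holds at $t=0$. By continuity, $[u]_N\le\eta$ on $[0,T^*)$, which contradicts Corollary \ref{cont}. Negative times follow by symmetry. \qed

\section{Global well-posedness in $H^{s_k}$}\label{S4}

\subsection{The energy on a right half-line}\label{S41}
Fix $0<t_0<\min(1,T^*)$. In this subsection we assume that, for some $0<\delta\le1/2$,
\begin{equation}\label{decay}
\|P_\lambda u_0\|_{L^2(N^2t/4,\infty)}\lesssim N^{-\sigma-\delta}t^{-\delta}\qquad(\lambda\ge N\ge1,\quad t_0/2\le t<T^*).
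\end{equation}
The kernel of $P_\lambda$ decays rapidly. So \eqref{decay} follows from \eqref{hyp} when $T^*<\infty$, and from the hypothesis of Theorem \ref{T2} for any $T^*$. Put
$$\gamma=\delta/6,\qquad\theta=\gamma/8,\qquad\gamma_1=\sigma\gamma/(k+2).$$
By \eqref{bern}, $[u]_N\le\eta$ implies $[u]_{N'}\le C\eta$ for $N'\ge N$. We fix $\eta$ so small that Proposition \ref{main} applies to $C\eta$ with $r\ge10\theta^{-2}$, and that Proposition \ref{ext} below applies to $\eta$.

In this subsection, in Subsection \ref{S43} and in Section \ref{S5}, constants may depend on $u_0$, $t_0$, $\delta$, $\eta$, and on $T^*$ if it is finite. They never depend on the frequencies.

The first lemma says that the high frequencies leave a right half-line.

\begin{lemma}\label{leave}
Suppose $[u]_N\le\eta$ on $[0,t]$, where $t\ge t_0/2$. If $\mu^{1-\theta}\ge N$ and $\mu^{1/\theta}\ge t$, then
$$\int_{x>-\mu^{2-2\theta}t/2}u_\mu(t)^2\,dx\lesssim\mu^{-2\sigma-\delta/2}t^{-\delta}.$$
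\end{lemma}
\begin{proof}
Let $N'$ be the least dyadic number with $N'\ge\mu^{1-\theta}$. Apply Proposition \ref{main}(a) on $[0,t]$, with $N'$ in place of $N$ and
$$w(x,t')=W(x-N'^2t/2+N'^2t').$$
At time $t$ this weight is bounded below on the region of integration. At time $0$, for $\lambda\ge N'$, \eqref{decay} gives
$$\int wu_\lambda^2\lesssim\min\{\lambda^{-2\sigma},N'^{-2\sigma-2\delta}t^{-2\delta}\}\le\lambda^{-\sigma}N'^{-\sigma-\delta}t^{-\delta}.$$
Hence the first term of $D_\mu$ is $O(N'^{-2\sigma-\delta}t^{-\delta})$. The second is $O(\mu^{-2}t^{-1})$, by the choice of $r$.
\end{proof}

\begin{lemma}\label{errors}
Let $T\ge1$, and let $I\subset[t_0/2,T^*)$ be an interval on which $t\sim T$. Suppose that $N$ is large and that $[u]_N\le\eta$ up to the right endpoint of $I$. Put $\Lambda=NT$ and $w=W(x/(N^2T))$, and let $M$ be the least dyadic number with $M\ge N\Lambda^\gamma$. Then
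\begin{equation}\label{high}
\sum_{\mu\ge M}\mu^{2\sigma}\Big(\sup_I\int wu_\mu^2+\mu^2\iint w_xu_\mu^2\Big)\lesssim\Lambda^{-3\gamma}.
\end{equation}
Suppose also that $|A|\lesssim N^2$, $|B|\lesssim w$, and $N^{-2}|\partial_x^jA|+|\partial_x^jB|\lesssim(N^2T)^{-j}$ for $j=1,3$. Then
\begin{equation}\label{err}
\Big|\iint A\cR^m_M\Big|+\Big|\iint B\cR^e_M\Big|\lesssim N^{2-2\sigma}\Lambda^{-\sigma\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Take a dyadic $N'\sim M^{1-\theta}$. Since $M\lesssim\Lambda^2$, Lemma \ref{leave} applies to every $\lambda\ge N'$. With the decay of $W$ on the left, it gives at the left endpoint of $I$
$$\int wu_\lambda^2\lesssim\lambda^{-2\sigma}\big(\lambda^{-\delta/2}T^{-\delta}+(N/\lambda^{1-\theta})^4\big).$$
Apply Proposition \ref{main} on $I$, with $N'$ in place of $N$. The second term of $D_\mu$ is negligible by the choice of $r$. We get
$$D_\mu\lesssim\mu^{-2\sigma}\Lambda^{-3\gamma}(M/\mu)^{3\gamma}\qquad(\mu\ge M/C_0).$$
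Part (a) now gives \eqref{high}. Part (b) bounds the second term of \eqref{err} by
$$M^{2-2\sigma}\big(\Lambda^{-3\gamma}+N^{-2}T^{-3/4}\big)\lesssim N^{2-2\sigma}\Lambda^{-\gamma}.$$
For the first term we use (b) with $w\equiv1$, for which $D_{M/C_0}\lesssim M^{-2\sigma}$. This gives the bound $N^2M^{-2\sigma}\le N^{2-2\sigma}\Lambda^{-2\sigma\gamma}$.
\end{proof}

Next we choose a good starting time. Define
$$c_\mu^2=\mu^{-\gamma_1}+\sup_{\lambda\ge1}\min\{\lambda/\mu,\mu/\lambda\}^\sigma\lambda^{2\sigma}\|P_\lambda u_0\|_2^2.$$
Then $\sum_{\mu\ge1}c_\mu^2<\infty$ and $c_\mu^2\le\max\{\mu/\lambda,\lambda/\mu\}^\sigma c_\lambda^2$.

\begin{lemma}\label{start}
Let $N$ be large, and let $M\sim N^{1+\gamma}$ be as in Lemma \ref{errors} with $T=1$. Then
\begin{equation}\label{kato}
\int_0^{t_0}\!\!\int\langle x/N^2\rangle^{-2}e(u_{\le M})\,dx\,dt\lesssim c_N^2N^{2-2\sigma}.
\end{equation}
Moreover, there is $t_N\in[t_0/2,t_0]$ such that
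$$\int W(x/N^2)\,e(u_{\le M}(t_N))\,dx\lesssim c_N^2N^{2-2\sigma}.$$
\end{lemma}
\begin{proof}
By compactness, $[u]_{N_0}\le\eta$ on $[0,t_0]$ for some fixed $N_0$. Apply Proposition \ref{main}(a) with $w\equiv1$ and with $w=W(x-x_0)$. For all $\mu\ge1$ we get
$$\sup_{[0,t_0]}\|u_\mu\|_2^2+\mu^2\sup_{x_0}\int_0^{t_0}\!\!\int_{x_0}^{x_0+1}u_\mu^2\lesssim c_\mu^2\mu^{-2\sigma}.$$
Hence $\mu^2\iint\langle x/N^2\rangle^{-2}u_\mu^2\lesssim\min\{\mu,N\}^2c_\mu^2\mu^{-2\sigma}$. This decays geometrically away from $\mu=N$. Since $E(u_{\le1})\lesssim1$, \eqref{kato} follows from \eqref{sum}.

We have $W(x/N^2)\lesssim\langle x/N^2\rangle^{-2}+1_{x>0}$. On $[t_0/2,t_0]$, Lemma \ref{leave} gives $\mu^2\int_{x>0}u_\mu^2\lesssim\mu^{2-2\sigma-3\gamma}$. In \eqref{sum} these terms add $O(M^{2-2\sigma-3\gamma})=O(N^{2-2\sigma-\gamma})$. So the last bound of the lemma holds on average over $[t_0/2,t_0]$, and hence at some time $t_N$.
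\end{proof}

\subsection{The exterior region}
In this subsection constants depend only on $k$. Define
$$\fe(f)=f^{k+2}+\int_0^1\big(|\Delta_hf|^2+|\partial_x\Delta_hf|^2\big)\frac{dh}{h^{1+2\sigma}}.$$
Let $w$ be $1$-admissible. For any $f$, and for any set $J$ of frequencies $\mu\ge1$ with $\|u_\mu\|_\infty\lesssim\mu^{2/k}$, we have
\begin{equation}\label{fe}
\iint w_x\fe(f)\lesssim\iint w_x\big(e(f)+f_{xx}^2\big),\qquad
\iint w_x\fe\Big(\sum_{\mu\in J}u_\mu\Big)\lesssim\sum_{\mu\in J}\mu^{2+2\sigma}\iint w_xu_\mu^2.
\end{equation}
The first bound follows from the fundamental theorem of calculus. The second follows from \eqref{sum} and Schur's test, since $\Delta_h$ acts on $u_\mu$ with norm $O(\min\{1,\mu h\})$.

Fix a smooth function $\chi$ equal to $1$ for $x\le-1/2$ and to $0$ for $x\ge-1/4$. Multiplication by $\chi(x/R)$ is bounded on $\dot H^\sigma$ uniformly in $R$, because $\sigma<1/2$.

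\begin{proposition}\label{ext}
There is $\eta_1>0$ with the following property. Let $\cT\ge4$ be dyadic. Let $u$ be a solution on $[0,T']$, $T'\le\cT$, with $[u(t)]_1\le\eta\le\eta_1$. Suppose that $\cT^{-1/2}\le\varepsilon\le\eta_1$ and
$$[u(0)]_1+\|\chi(x/\cT)u(0)\|_{\dot H^\sigma}\le\varepsilon,\qquad\iint_{|x|\le6\cT}\fe(u)\le\frac{\varepsilon^2\cT}{\log\cT}.$$
Then $\|\chi(x/(24\cT))u(t)\|_{\dot H^\sigma}\lesssim\varepsilon$ on $[0,T']$.
\end{proposition}
\begin{proof}
\emph{Step 1: the boxes.} Put $y=x+t+x_0$. Averaging over $x_0\in[\cT,2\cT]$, we can choose $x_0$ in this interval so that
\begin{equation}\label{line}
\iint_{|y|\le3\cT}\langle y\rangle^{-1}\fe(u)\lesssim\varepsilon^2.
\end{equation}
Let $\Omega=\{y<0\}$. In the coordinates $(y,t)$ we cover the time slab by the following boxes $Q$, each with a size $d_Q$ and a weight $\omega_Q$; here $i$ and $n$ are integers.
\begin{itemize}
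\item The unit boxes $[i,i+1)\times[n,n+1)$, $i\ge-4$, with $d_Q=1$ and $\omega_Q=\langle i\rangle^{-4}$.
\item The boxes $[-2d,-d)\times[nd,(n+1)d)$, for dyadic $4\le d\le\cT$, with $d_Q=d$ and $\omega_Q=1$.
\item The box $Q_\infty=\{y<-2\cT\}$, with $d_Q=\cT$ and $\omega_Q=1$.
\end{itemize}
Let $Q^*$ be the $d_Q/2$-neighborhood of $Q$ in the maximum norm. It meets boundedly many boxes, and these have comparable weights.

Apply Proposition \ref{main}(a) with $N=L=1$ on time intervals of length at most $2$. There $\sum\mu^{2\sigma}D_\mu\lesssim\eta^2$. With \eqref{fe} this gives
\begin{equation}\label{unit}
\iint_{Q^*}\fe(u)\lesssim\eta^2\qquad\text{for every unit box }Q.
\end{equation}

Restrict all sets to the times $t\le\tau$, and put
$$\mathcal S(\tau)=\|u\|_{S(\Omega)}+\sup_{Q\text{ unit}}\|u\|_{S(Q)}.$$
This function is continuous and vanishes at $\tau=0$. Let $\eta_2\gg\eta_1$ be a small constant. We assume $\mathcal S(\tau)\le\eta_2$ and prove $\mathcal S(\tau)\le\eta_2/2$.

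\emph{Step 2: finite differences.} For $0<h<1$ let $f=\Delta_hu$ and $F=\Delta_h(u^p)$. Let $\chi_Q$ be a cutoff equal to $1$ on $Q$, supported in $Q^*$, with derivatives of size $O(1/d_Q)$. Then
\begin{align*}
(\partial_t+\partial_x^3)(\chi_Qf)={}&\partial_x\big(\chi_QF+3(\partial_x\chi_Q)f_x\big)\\
&+(\partial_t\chi_Q+\partial_x^3\chi_Q)f-(\partial_x\chi_Q)F.
\end{align*}
We apply Lemma \ref{linear}. The derivatives of $\chi_Q$ are supported in a set of diameter $O(d_Q)$. We split the last term at frequency one. Its high part is the derivative of a function with $L^1_xL^2_t$ norm $O(\|1_{Q^*}F\|_{L^1_xL^2_t})$. Its low part obeys the same bound in $L^1_tL^2_x$. By \eqref{holder}, $\|1_{Q^*}F\|_{L^1_xL^2_t}\lesssim\eta_2^k\|f\|_{X(Q^*)}$. Therefore
$$\|f\|_{X(Q)}^2\lesssim\|\chi_Qf(0)\|_2^2+d_Q^{-1}\iint_{Q^*\setminus Q}(f^2+f_x^2)+\eta_2^{2k}\|f\|_{X(Q^*)}^2.$$

Put $n_Q^2=\int_0^1\|\Delta_hu\|_{X(Q)}^2h^{-1-2\sigma}dh$. These numbers are bounded uniformly in $Q$, by Lemma \ref{linear} and the finiteness of $\|u\|_S$. We multiply the last inequality by $\omega_Qh^{-1-2\sigma}$, integrate in $h$, sum in $Q$, and absorb the last term. On $Q^*\setminus Q$ we have $\omega_Q/d_Q\lesssim\langle y\rangle^{-1}$. So we can use \eqref{line} for the boxes in $y\le2\cT$ and \eqref{unit} for the others. We find
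\begin{equation}\label{nQ}
\sum_Q\omega_Qn_Q^2\lesssim[u(0)]_1^2+\varepsilon^2+\cT^{-2}\lesssim\varepsilon^2.
\end{equation}
If instead we take the supremum over the unit boxes and use \eqref{unit} and \eqref{nQ}, we find $n_Q\lesssim\eta+\varepsilon$ for every unit box.

\emph{Step 3: comparison with a small solution.} Let $u^-$ be the solution with data $\chi(x/\cT)u(0)$. By Theorem \ref{local}(iii), Lemma \ref{linear} and \eqref{holder},
$$\|u^-\|_S+\|u^-\|_{L^\infty_t\dot H^\sigma}\lesssim\varepsilon,\qquad\|\Delta_hu^-\|_X\lesssim|h|^\sigma\varepsilon.$$
Let $g=u-u^-$ and $P=P_{\le1/8}$. We claim that
\begin{equation}\label{g}
\|g\|_{X(\Omega)}\lesssim\varepsilon.
\end{equation}

The operator $1-P$ is an average of the differences $\Delta_h$ against a Schwartz kernel. If $n=\lceil|h|\rceil$, then $\Delta_h$ is, up to sign, a sum of $n$ translates of $\Delta_{|h|/n}$ by distances at most $n$. So \eqref{nQ} and the bound on $\Delta_hu^-$ give $\|(1-P)g\|_{X(\Omega)}\lesssim\varepsilon$.

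For $Pg$ we use Duhamel's formula, with the source $\partial_xP\tilde F$, where $\tilde F=u^p-(u^-)^p$. By Lemma \ref{linear}, the part $1_\Omega\tilde F$ contributes $O((\eta_2^k+\varepsilon^k)\|g\|_{X(\Omega)})$, which can be absorbed.

For the other terms we use nonstationary phase: the kernels of $U(s)P$ and $\partial_xU(s)P$ are $O(\langle x\rangle^{-100})$ for $x\le-s\le0$. The function $g(0)$ is supported in $x\ge-\cT/2$ and is bounded in $L^1$ of unit intervals. So it contributes $O(\cT^{-1})$. If $(x,t)\in\Omega$, $(x',t')\notin\Omega$ and $t'\le t$, then
$$x'-x=(t-t')+|y|+y'.$$
By Young's inequality on unit cells, the part $1_{\Omega^c}\tilde F$ therefore contributes at most a multiple of
$$\Big(\sum_{Q\text{ unit}}\omega_Q\|\tilde F\|_{L^1(Q)}^2\Big)^{1/2}.$$
For a unit box, $\|u^p\|_{L^1(Q)}^2\le\iint_Qu^k\iint_Qu^{k+2}\lesssim\iint_Q\fe(u)$. These terms have weighted sum $O(\varepsilon^2)$, by \eqref{line} and \eqref{unit}. Also $\|(u^-)^p\|_{L^1(Q)}\lesssim\|u^-\|_{S(Q)}^p$. For fixed $i$, the projections of the unit boxes on the $x$-axis have bounded overlap. Since $2p\ge5k/4$, these terms too have weighted sum $O(\varepsilon^2)$. This proves \eqref{g}.

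\emph{Step 4: conclusion.} We use an argument of Hedberg \cite{He}. Let $u^{(\ell)}$ be the convolution of $u$ with a smooth probability density at scale $\ell\le1$, supported in $(0,\ell)$. Let $G^2=\int_0^1|\Delta_hu|^2h^{-1-2\sigma}dh$. Then $|u-u^{(\ell)}|\lesssim\ell^\sigma G$, and $|u^{(\ell)}|\lesssim\eta^c\ell^{-2/k}$ by \eqref{bern}. Taking $\ell=\min\{1,G^{-2}\}$ at each point, we get
$$|u-u^{(1)}|\lesssim G^{4/k}.$$
By Minkowski's inequality and Step 2, the norms of $u-u^{(1)}$ in $S(\Omega)$ and in $S(Q)$, for unit boxes $Q$, are $O((\eta+\varepsilon)^{4/k})$.

On unit boxes we also have $\|u^{(1)}\|_{S(Q)}\lesssim\eta^c$. On $\Omega$ we write $u^{(1)}=(u^-)^{(1)}+g^{(1)}$. Since $g^{(1)}$ is bounded, \eqref{holder} and \eqref{g} give $\|u^{(1)}\|_{S(\Omega)}\lesssim\varepsilon^{4/k}$. Hence $\mathcal S(\tau)\lesssim\eta_1^c$, which is at most $\eta_2/2$ if $\eta_1$ is small.

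By continuity, \eqref{nQ} and \eqref{g} hold up to the time $T'$. The function $\chi(x/(24\cT))$ and its translates by at most $1$ are supported in $Q_\infty$. So
$$\|\chi(x/(24\cT))g(t)\|_{H^\sigma}\lesssim\|g\|_{X(\Omega)}+n_{Q_\infty}+\|u^-(t)\|_{\dot H^\sigma}\lesssim\varepsilon.$$
Adding the contribution of $u^-$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S43}
Suppose $T^*<\infty$, so that \eqref{decay} holds. Since $\sum c_N^2<\infty$, there is a sequence of dyadic $N\to\infty$ along which
$$c_N^2\log N\to0.$$
Below, $o(1)$ refers to this sequence. By compactness, $[u]_N=o(1)$ on $[0,t_0]$. Suppose that $[u]_N\le\eta$ on $[0,T']$, where $t_0\le T'<T^*$. We show that $[u]_N=o(1)$ on $[0,T']$, uniformly in $T'$.

Use Lemmas \ref{errors} and \ref{start} with $T=1$ and $I=[t_N,T']$. Let $v=u_{\le M}$ and $w=W(x/N^2)$. We integrate \eqref{lawe} against $w$. Since $\iint|w_{xxx}|e(v)\lesssim N^{-6}M^2$, we obtain
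\begin{equation}\label{en}
\sup_I\int we(v)+\iint w_xq(v)\lesssim c_N^2N^{2-2\sigma}.
\end{equation}
Also, Proposition \ref{main}(a) on $[0,T']$ with $w\equiv1$ gives
\begin{equation}\label{tail}
\sup_{[0,T']}\|u_{>M}\|_{\dot H^\sigma}\lesssim[u_0]_N+N^{-1}=o(1).
\end{equation}

Now rescale. Put $\tilde u(x,t)=N^{-2/k}u(x/N,t_N+t/N^3)$, define $\tilde v$ in the same way, and let $\tilde w=W(x/N^3)$. Let $\cT\ge4$ be the least dyadic number with $\cT\ge N^3T^*$. We have $\tilde w_x\lesssim\tilde w/\cT$ everywhere, and $\tilde w_x\gtrsim1/\cT$ for $|x|\le6\cT$. So \eqref{en}, \eqref{high} and \eqref{fe} give
$$\iint_{|x|\le6\cT}\fe(\tilde u)\lesssim c_N^2\,\cT.$$
By compactness of $u([0,t_0])$, we also have $\|\chi(x/\cT)\tilde u(0)\|_{\dot H^\sigma}=o(1)$. Thus Proposition \ref{ext} applies with some $\varepsilon=o(1)$.

Let $\chi_1=\chi(x/(24\cT))$ and write
$$\tilde u=\chi_1\tilde u+(1-\chi_1)\tilde v+(1-\chi_1)(\tilde u-\tilde v).$$
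The first term is $o(1)$ in $\dot H^\sigma$ by Proposition \ref{ext}, and so is the third by \eqref{tail}. For the second, \eqref{en} and $\|\tilde v\|_2^2\lesssim N^{2\sigma}$ give
$$E\big((1-\chi_1)\tilde v\big)\lesssim\int\tilde w\,e(\tilde v)+\cT^{-2}\|\tilde v\|_2^2=o(1).$$
Hence $[\tilde u(t)]_1=o(1)$, that is, $[u]_N=o(1)$ on $I$.

For one large $N$ in the sequence, the bound $[u]_N\le\eta$ on $[0,T']$ thus improves to $[u]_N\le\eta/2$. By continuity, $[u]_N\le\eta$ on $[0,T^*)$. This contradicts Corollary \ref{cont}. \qed

\section{Scattering}\label{S5}

In this section we prove Theorem \ref{T2}. By symmetry it is enough to consider $t>0$. The solution is global by Theorem \ref{T1}. Condition \eqref{decay} holds with some $\delta\le2\alpha-\sigma$, and we keep the notation of Subsection \ref{S41}.

\subsection{A monotonicity formula}
Let $B_0$ be nondecreasing, with $B_0'\in C_c^\infty$ and $B_0(-\infty)=0$. Let $A_0\ge0$ satisfy $A_0'(s)=sB_0'(s)$. For a large dyadic $\nu$ put
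$$A=\nu^2A_0\Big(\frac x{\nu^2t}\Big),\qquad B=B_0\Big(\frac x{\nu^2t}\Big).$$
Let $I_0=[t_\nu,2)$, and $I_n=[2^n,2^{n+1})$ for $n\ge1$. On $I_n$ let $v=u_{\le M_n}$, where $M_n$ is the least dyadic number with $M_n\ge\nu(\nu2^n)^\gamma$. Define
$$\Phi_\nu(t)=\int\big(Av^2+6Be(v)\big)\,dx,\qquad\kappa=\frac{k+4}{k+2}.$$

\begin{lemma}\label{mono}
If $[u]_\nu\le\eta$ on $[0,T']$, then on $[t_\nu,T']$
$$\sup_t\Phi_\nu+\iint B_x\Big(\Big(3v_{xx}-\frac xtv-\kappa v^p\Big)^2+v^{2p}\Big)\lesssim\Phi_\nu(t_\nu)+\nu^{2-2\sigma-\gamma_1}.$$
\end{lemma}
\begin{proof}
Write $s=x/t$. Then $B_t=-sB_x$, $A_x=sB_x$ and $A_t=-s^2B_x$. By \eqref{lawm} and \eqref{lawe}, inside $I_n$ we have
\begin{align*}
\Phi_\nu'={}&-\int B_x\big(s^2v^2+s(j(v)+6e(v))+6q(v)\big)\\
&+\int\big(A_{xxx}v^2+6B_{xxx}e(v)\big)+\int\big(A\cR^m_{M_n}+6B\cR^e_{M_n}\big).
\end{align*}
Since $j(v)+6e(v)=6v_x^2+2\kappa v^{p+1}$, the expression multiplying $B_x$ equals
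\begin{align*}
&(3v_{xx}-sv-\kappa v^p)^2+(12-6\kappa)pv^{p-1}v_x^2+(3-\kappa^2)v^{2p}\\
&\qquad+3s(v^2)_{xx}+\tfrac{6\kappa}{p+1}(v^{p+1})_{xx}.
\end{align*}
The first three terms are nonnegative, because $\kappa\le5/4$. After integration by parts, the last two give further terms with $A_{xxx}v^2$ and $B_{xxx}v^{p+1}$.

Put $\Lambda=\nu2^n$. As $E(v)\lesssim M_n^2$, all terms with three derivatives on $A$ or $B$ have integral $O(\Lambda^{-1})$ over $I_n$. By \eqref{err} with $N=\nu$ and $T=2^n$, the remainders contribute $O(\nu^{2-2\sigma}\Lambda^{-\sigma\gamma})$.

At the end of $I_n$, either $v$ is unchanged or it jumps by $f=u_{2M_n}$. By \eqref{bern} and \eqref{high},
$$\int\big(Af^2+6Be(f)\big)\lesssim\nu^{2-2\sigma}\Lambda^{-\sigma\gamma}.$$
Use $|a+b|^d\le(1+\epsilon)|a|^d+C\epsilon^{1-d}|b|^d$ with $d=2$ and $d=k+2$, and $\epsilon=\Lambda^{-\gamma_1}$. It shows that $\Phi_\nu$ jumps by at most $C\Lambda^{-\gamma_1}(\Phi_\nu+\nu^{2-2\sigma})$. The lemma follows, since $\sum_n(\nu2^n)^{-\gamma_1}\lesssim\nu^{-\gamma_1}$.
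\end{proof}

\subsection{Uniform bounds}
Choose $B_0'$ supported in $[-2,-1]$, with $B_0(\infty)=1$ and $A_0(\infty)=0$. Then $A\sim\nu^2(1-B)$.

We first bound $\Phi_\nu(t_\nu)$. Integrate \eqref{lawm}, at frequency $M_0$, against $\chi(x/(\nu^2t_0))$ over $[0,t_\nu]$. We use \eqref{kato} for the flux, and Proposition \ref{main}(b) with $w\equiv1$ for the remainder. This gives
$$\int_{x<-\nu^2t_0/2}v(t_\nu)^2\lesssim\int_{x<-\nu^2t_0/4}u_0^2+M_0^{-2\sigma}+c_\nu^2\nu^{-2\sigma}\lesssim c_\nu^2\nu^{-2\sigma}.$$
Together with Lemma \ref{start}, it gives $\Phi_\nu(t_\nu)\lesssim c_\nu^2\nu^{2-2\sigma}$.

Let $N$ be large. Suppose that $[u]_N\le c\eta$ on $[0,T']$, with $c$ so small that $[u]_\nu\le\eta$ for all $\nu\ge N$. Lemma \ref{mono} gives $\Phi_\nu\lesssim c_\nu^2\nu^{2-2\sigma}$ on $[t_0,T']$ for all these $\nu$. Write $u_{\le\nu}=P_{\le\nu}((1-B)v)+P_{\le\nu}(Bv)$. We have
$$\|(1-B)v\|_2^2\lesssim\nu^{-2}\Phi_\nu,\qquad E(Bv)\lesssim\Phi_\nu+\nu^{-4}.$$
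By Bernstein's inequality, for $\nu\ge N$ and $t_0\le t\le T'$,
\begin{equation}\label{env}
E(u_{\le\nu}(t))\lesssim c_\nu^2\nu^{2-2\sigma},\qquad\|u_\nu(t)\|_2\lesssim c_\nu\nu^{-\sigma},\qquad\|u(t)\|_{L^2(x<-2\nu^2t)}\lesssim\nu^{-\sigma}.
\end{equation}
So $[u(t)]_N^2\lesssim\sum_{\nu\ge N}c_\nu^2$, with a constant independent of $N$ and $T'$. For large $N$ this improves the assumed bound, which also holds with room to spare on $[0,t_0]$. By continuity, \eqref{env} holds for all $t\ge t_0$. In particular, $u$ is bounded in $H^\sigma$.

\subsection{Proof of Theorem \ref{T2}}
Fix a large $\nu$, and apply Lemma \ref{mono} again, now with $B_0'=1$ on $[-4,4]$. Then $B_x=1/(\nu^2t)$ for $|x|\le4\nu^2t$. Since $\int^\infty dt/t$ diverges, there are times $T_n\to\infty$ at which
$$\Big\|3v_{xx}-\frac x{T_n}v\Big\|_{L^2(|x|\le4\nu^2T_n)}\to0.$$
Let $f_n=\phi(x/(2\nu^2T_n))v(T_n)$. Since $\|v(T_n)\|_{H^1}\lesssim_\nu T_n^\gamma$, we get
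$$\|xU(-T_n)f_n\|_2=\|(x-3T_n\partial_x^2)f_n\|_2=o(T_n).$$
Using $\|f\|_1^2\lesssim\|f\|_2\|xf\|_2$, we deduce $\|U(-T_n)f_n\|_1=o(T_n^{1/2})$. The dispersive estimate $\|U(t)P_\mu f\|_\infty\lesssim(\mu t)^{-1/2}\|f\|_1$ then gives, for each fixed $\mu$,
$$\sup_{t\ge0}\|U(t)P_\mu f_n\|_\infty\to0.$$

For smooth solutions, \eqref{lawm} holds with $v=u$ and no remainder. Integrate it against an increasing cutoff at scale $T_n$, use $j\ge0$, and pass to the limit from smooth solutions. This gives
$$\int_{x>T_n}u(T_n)^2\le\int_{x>T_n/2}u_0^2+O(T_n^{-2})\to0.$$
With \eqref{env} it follows that $\limsup_n\|u(T_n)-f_n\|_2\lesssim\nu^{-\sigma}$. By \eqref{holder} and Bernstein's inequality,
\begin{equation}\label{last}
\limsup_n\|U(t)u_\mu(T_n)\|_{S([0,\infty))}\lesssim(\mu^{1/2}\nu^{-\sigma})^{1-4/k}.
\end{equation}

Let $\epsilon>0$. By \eqref{env} and conservation of mass, there is $\mu_0$ such that the frequencies of $u(t)$ outside $[1/\mu_0,\mu_0]$ have $\dot H^\sigma$ norm at most $\epsilon$, for all $t\ge t_0$. We apply \eqref{last} to the finitely many remaining $\mu$, taking first $\nu$ and then $n$ large. This gives
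$$\|U(t)u(T_n)\|_{S([0,\infty))}\lesssim\epsilon.$$
For small $\epsilon$, Theorem \ref{local}(ii) shows that $\|u\|_{S([T_n,\infty))}<\infty$. By Theorem \ref{local}(i), $u$ scatters in $H^\sigma$. \qed

\end{document}
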